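\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\newtheorem{acor}[athm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\GrB}{\mathrm{Gr}_{\mathfrak{B}}}
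\newcommand{\sm}{\smallsetminus}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\hocolim}{hocolim}

\title{Cantor sets, self-similarity and the homology of big mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mapping class group of the sphere minus a Cantor set has the homology of $BSO(3)$ and that the mapping class group of the blooming Cantor tree surface is acyclic. More generally, we determine the homology for the connected sum of any finite-type surface with any binary tree surface, extending the theorem of Palmer and Wu for the disc. We also classify the one-holed self-similar surfaces with acyclic mapping class group; for all others the homology is uncountable in every positive degree. Finally, we answer a question of Palmer and Wu on surfaces with countably many ends.
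\end{abstract}
\maketitle

\section*{Introduction}

The theorems of Harer \cite{Har85} and of Madsen and Weiss \cite{MW07} describe the homology of the mapping class group of a compact surface in a range of degrees that grows with the genus. When $S$ has infinite type, the group $\Map(S)=\pi_0\Homeo(S)$ is uncountable,\footnote{Homeomorphisms preserve the orientation and fix the boundary pointwise. Mapping class groups are regarded as discrete groups.} and yet its homology can sometimes be determined in every degree.

The basic example is the complement of a Cantor set $\cC$ in a finite-type surface $A$. Calegari and Chen proved that $H_1(\Map(A\sm\cC))\cong H_1(\Map(A))$ \cite{CC22} and that $H_2(\Map(\bS^2\sm\cC))\cong\bZ/2$ \cite{CC21}. Palmer and Wu \cite{PW1} obtained all degrees when $A$ is the disc or the plane, by proving that the mapping class group of every one-holed binary tree surface is acyclic. In the opposite direction, building on \cite{Dom22,MT21}, they found many surfaces for which the homology is uncountable in every positive degree \cite{PW2}. Degree-one results for other highly symmetric surfaces appear in \cite{MT21,Vla24}.

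In this paper we remove the restriction on $A$, and we find the exact extent of acyclicity among one-holed self-similar surfaces.

\subsection*{Results.}

A map is \emph{acyclic} if its homotopy fibre has the integral homology of a point. It then induces isomorphisms on homology for all local coefficient systems on its target.

\begin{athm}\label{thm:A}
For every finite-type surface $A$, the forgetful map $B\Map(A\sm\cC)\to B\Homeo(A)$ is acyclic. In particular,
\[
H_*(\Map(\bS^2\sm\cC))\cong H_*(BSO(3)),
\]
and $\Map(A\sm\cC)\to\Map(A)$ has acyclic kernel if $A$ is not the sphere, the torus, the plane or the open annulus.
\end{athm}

\subsection*{Results for tree surfaces.}

We use the notation of \cite{PW1}. For a surface $\Sigma$ without boundary, the \emph{binary tree surface} $\GrB(\Sigma)$ is the connected sum of copies of $\Sigma$ placed at the vertices of the infinite rooted binary tree. Deleting an open disc from it gives $\fB(\Sigma)$. Using a ray in place of the tree gives the one-holed \emph{linear surface} $\fL(\Sigma)$. The main theorem of \cite{PW1} states that $\Map(\fB(\Sigma))$ is acyclic for every $\Sigma$. We generalise it in two directions, using it as an input for both.

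Consider first $S=A\mathbin{\#}\GrB(\Sigma)$, where $A$ has finite type and $n$ punctures. If $\Sigma$ has a puncture, then filling in the punctures of $A$ does not change $S$, so in that case we take $n=0$.

\begin{athm}\label{thm:B}
Let $S=A\mathbin{\#}\GrB(\Sigma)$ be as above.
\begin{enumerate}
\item If $\Sigma$ has genus zero, the forgetful map $B\Map(S)\to B\Homeo(A)$ is acyclic.
\item If $\Sigma$ has positive genus, the map $B\Map(S)\to B(SO(2)\wr\mathfrak S_n)$ classifying the tangent planes at the punctures is acyclic. In particular $\Map(S)$ is acyclic for every compact $A$.
\end{enumerate}
\end{athm}

Theorem \ref{thm:A} is the case $\Sigma=\bS^2$. The case $A=\bS^2$, $\Sigma=T^2$ says that the blooming Cantor tree surface has acyclic mapping class group.

\begin{rem}
The calculation in \cite{PW1} for $\GrB(\Sigma)\sm pt$ should be read as concerning the mapping classes that fix the added puncture. These form a proper subgroup when $\Sigma$ has punctures. We also note that \cite{PW1} mentions work in progress of Calegari, Chen and Wahl on related topics. We have not seen that work, and it may overlap with Theorem \ref{thm:A}.
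\end{rem}

The second generalisation rests on the observation that $\fB(\Sigma)\cong\fL(\GrB(\Sigma))$ and that $\GrB(\Sigma)$ is idempotent under connected sum. Idempotence alone turns out to suffice.

\begin{athm}\label{thm:C}
If $\Sigma\mathbin{\#}\Sigma\cong\Sigma$, then $\Map(\fL(\Sigma))$ is acyclic.
\end{athm}

For example, one may take $\Sigma=\GrB(\bS^2)\mathbin{\#}\GrB(T^2)$. Then $\fL(\Sigma)$ is not a binary tree surface, since exactly one of its non-planar ends is a limit of planar ends.

\subsection*{The converse.}

\begin{defn}
A \emph{piece} of a surface $S$ is a closed subsurface bounded by one circle. A one-holed surface $S$ is \emph{self-similar} (cf.~\cite{MR23}) if it has an end all of whose neighbourhoods contain a piece homeomorphic to $S$. An end $x$ of any surface is \emph{attracting} if there are a homeomorphism $h$ and a piece $U$ such that $h(U)\subset\operatorname{int}U$ and the $h^n(U)$ form a neighbourhood basis of $x$.
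\end{defn}

\begin{athm}\label{thm:D}
The vector space $H_i(\Map(S);\bQ)$ has dimension $2^{\aleph_0}$ in each of the following cases:
\begin{enumerate}
\item $i\geq1$, and $S$ has an end that has finite $\Map(S)$-orbit and is not attracting;
\item $i\geq2$, and $S$ has infinite type and countably many ends.
\end{enumerate}
\end{athm}

It follows that Theorem \ref{thm:C} is optimal among self-similar surfaces, a class that contains every $\fL(\Sigma)$ and $\fB(\Sigma)$. No tameness assumption on the ends is needed.

\begin{acor}\label{cor:E}
For a one-holed self-similar surface $S$, the following are equivalent:
\begin{enumerate}
\item $\Map(S)$ is acyclic;
\item $H_i(\Map(S))$ is countable for some $i\geq1$;
\item $S\cong\fL(\Sigma)$ for some $\Sigma$ with $\Sigma\mathbin{\#}\Sigma\cong\Sigma$.
\end{enumerate}
\end{acor}

\begin{rem}
Palmer and Wu ask in \cite{PW2} whether $\Map(S)$ has uncountable homology in all positive degrees whenever $S$ has infinite type and countably many ends. They prove this for the Loch Ness monster surface, and in finite genus for the end spaces $\omega^{\alpha+1}+1$. By Theorem \ref{thm:D} the answer is yes in all degrees $i\geq2$. In degree one it is no: for Jacob's ladder we find $H_1\cong(\bZ/2)^2$ (Proposition \ref{prop:ladder}).
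\end{rem}

\begin{rem}
We do not obtain a formula for all surfaces. New classes already appear for $\GrB(T^2\sm pt)\mathbin{\#}\GrB(T^2\sm\cC)$. Its non-planar ends form two invariant Cantor sets, and the flux of genus between them (cf.~\cite{APV20}) maps its mapping class group onto $\bZ$.
\end{rem}

\subsection*{Strategy.}

The proof of Theorem \ref{thm:C} is modelled on the argument of Segal \cite{Seg78} and McDuff \cite{McD80} for diffeomorphisms of half-open cylinders. One fragments the group along sequences of cuts and compares the fragments with infinite products. A homological stability argument in the style of \cite{RWW17,PW1} then deals with the boundary. For Theorem \ref{thm:B} we resolve $\Map(S)$ by stabilisers of finitely many ends, and reduce these to the disc by cutting along arcs. Theorem \ref{thm:D} uses Domat's idea \cite{Dom22} of detecting homology with a sequence of Bestvina--Bromberg--Fujiwara quasimorphisms; a related division of ends into cases governs automatic continuity in \cite{BDR24}. At an attracting end these quasimorphisms exist only on the kernel of a flux homomorphism, which costs one degree.

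\subsection*{Outline.}

After the background in \S\ref{s:bg}, we prove Theorem \ref{thm:C} in \S\ref{s:ray} and Theorem \ref{thm:B} in \S\ref{s:arcs}. Theorem \ref{thm:D} and Corollary \ref{cor:E} are proven in \S\ref{s:unc}.

\section{Background}\label{s:bg}

\subsection{Surfaces and connected sums}

Surfaces are second countable, connected and oriented, with compact boundary. A \emph{puncture} is an isolated planar end. By \cite{Ric63}, surfaces are classified by the genus, the number of boundary circles and the pair (ends, non-planar ends). When the first two invariants agree, every homeomorphism of these pairs is induced by a homeomorphism of surfaces.

The \emph{type} $[Y]$ of a surface $Y$ is the homeomorphism class obtained by capping its boundary with discs. Types form a commutative monoid under connected sum, written additively, with $0=[\bS^2]$. We write $a\leq b$ if $b=a+c$ for some $c$. A separating curve splits $[Y]$ as a sum, and every splitting arises in this way, with any prescribed distribution of the boundary circles.

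If two ends $*$ (on the left) and $x$ (on the right) are specified, a \emph{cross-curve} is a simple closed curve separating them. A \emph{region} is the closed subsurface between two disjoint cross-curves. We write $\fL(a_1,a_2,\ldots)$ for the chain of two-holed surfaces of types $a_1,a_2,\ldots$, and $\fL(a)=\fL(a,a,\ldots)$. Its \emph{level end} is the end to which the terms converge. The following is an Eilenberg swindle.

\begin{lem}\label{lem:swindle}
If $b_n\leq k_na$ for some integers $k_n\geq1$, then $\fL(a+b_1,a+b_2,\ldots)\cong\fL(a)$ by a homeomorphism preserving the level end.
\end{lem}
\begin{proof}
By the classification, a chain is unchanged if its terms are permuted or are each split into finitely many summands. Write $k_na=b_n+c_n$. Both sides can be rearranged into the chain in which $a$, every $b_n$ and every $c_n$ occur infinitely often.
\end{proof}

Let $\beta=[\GrB(\Sigma)]$. Then $2\beta=\beta$ \cite{PW1}, and $\beta=[\Sigma]+2\beta=[\Sigma]+\beta$. Following a ray in the tree therefore gives $\fB(\Sigma)\cong\fL(\beta)$, with any chosen end of the tree as level end. By Lemma \ref{lem:swindle},
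\begin{equation}\label{eq:absorb}
\beta+a=\beta\qquad\text{for all }a\leq\beta.
\end{equation}

\begin{lem}\label{lem:moved}
Let $S$ be a one-holed surface that is self-similar at the end $x$. If some homeomorphism of $S$ moves $x$, then $S\cong\fB([S])$.
\end{lem}
\begin{proof}
There are disjoint copies of $S$ near $x$ and near its image. Hence every neighbourhood of $x$ contains a copy of $S$ that does not have $x$ as an end. Thus $S=\fL(a_1,a_2,\ldots)$ with $[S]\leq a_n\leq[S]$, and $S\cong\fL([S])$ by Lemma \ref{lem:swindle}. By removing two distant terms of this chain, we split the end space $E$ into three clopen copies of $E$, two of which have arbitrarily small diameter. Repeat this inside the two small copies, with diameters tending to zero. This identifies $E$, and its non-planar part, with the end space of $\fB([S])$. The genera are both $0$ or both $\infty$.
\end{proof}

\subsection{Mapping class groups}\label{ss:mcg}

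The components of $\Homeo(S)$ are weakly contractible unless $S$ is the sphere, torus, plane or open annulus \cite{Ham66,Yag00}. We pass freely between homeomorphisms and diffeomorphisms \cite[Appendix A]{PW1}. We write $\Map(S,y)$ for the classes fixing each member of a tuple $y$ of ends or marked points.

A mapping class \emph{is the identity on} a subset if some representative is. We use the following standard consequence of the Alexander method \cite{FM12,HMV19} without comment. Given a locally finite family of disjoint closed infinite-type subsurfaces with essential boundary, a class that is the identity on each of them is the identity on their union. Such classes form the product of the mapping class groups of the complementary components. The analogous statement holds when we also cut along finitely many arcs.

\subsection{Arc complexes and group actions}

\begin{thm}\label{thm:arcs}
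Let $S$ be a surface of genus $g\leq\infty$ with non-empty boundary. In the following, simplices are isotopy classes of systems of arcs with disjoint interiors.
\begin{enumerate}
\item \cite[Proposition 7.2]{HW10} Fix a finite set $\varnothing\neq\Delta\subset\partial S$ and $N$ interior points. The complex of systems of arcs from $\Delta$ to distinct ones of these points is $(N-2)$-connected.
\item \cite[Theorem 4.9]{Wah13} Fix distinct $b_0,b_1\in\partial S$. The complex of systems of arcs from $b_0$ to $b_1$ that have connected complement, and whose anticlockwise order at $b_0$ is their clockwise order at $b_1$, is $(g-2)$-connected.
\end{enumerate}
\end{thm}

The references treat compact $S$. The general case is the colimit over an exhaustion by compact subsurfaces whose complementary components are pieces.

\begin{lem}\label{lem:ss}
Let $G$ act on a contractible semi-simplicial set, transitively on $p$-simplices for each $p$, with stabilisers $G_p$. Let $d\geq1$ and suppose that $H_q(G_p)=0$ for $0<q<d$ and all $p$. Then $H_d(G)$ is the cokernel of the difference of the two face maps $H_d(G_1)\to H_d(G_0)$.
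\end{lem}
\begin{proof}
In the spectral sequence $E^1_{p,q}=H_q(G_p)\Rightarrow H_{p+q}(G)$, the rows $0<q<d$ vanish and $E^2_{p,0}=0$ for $p>0$.
\end{proof}

\section{Infinite iteration along a ray}\label{s:ray}

In this section $e\neq0$ is a type with $2e=e$, and $x$ is the level end of $U=\fL(e)$.

\begin{thm}\label{thm:ray}
The group $\Map(U,x)$ is acyclic.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:C}]
For $\Sigma=\bS^2$ the group is trivial. Otherwise, apply Theorem \ref{thm:ray} if every homeomorphism fixes the level end. If not, apply Lemma \ref{lem:moved} and the main theorem of \cite{PW1}.
\end{proof}

\subsection{Blocks and words}

Extend $U$ to a bi-infinite chain $W$ of two-holed surfaces of type $e$, glued along \emph{standard curves} $\gamma_n$, $n\in\bZ$, and let $*$ be its left end. A cross-curve is \emph{neutral} if the region between $\gamma_{-n}$ and it has type $e$ for all large $n$. A \emph{block} is a region of type $e$ bounded by neutral curves. We will repeatedly use the following fact:
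\begin{equation}\label{eq:block}
\text{\emph{a region between neutral curves that contains a block is a block.}}
\end{equation}
Indeed, its type $a$ satisfies $a+e=a$ since it contains a block, and $e+a=e$ by neutrality.

Let $G\subset\Map(W,x)$ consist of the classes that are the identity near $*$. These take blocks to blocks. Let $H\subset G$ consist of those that are also the identity near $x$.

An open embedding $\theta\colon W\to W$ is \emph{admissible} if it takes the terms of the chain to blocks, preserving the orientation and the left-to-right order. It then takes all blocks to blocks, and it induces $\theta_*\colon H\to H$ by extension by the identity. Given a word $g_{\lambda_1}\cdots g_{\lambda_m}$ in variables $g_\lambda$, $\lambda\in\Lambda$, choose admissible $\theta_1,\ldots,\theta_m$ with disjoint images, ordered from left to right. We obtain a homomorphism
\[
H^\Lambda\longrightarrow H,\qquad g\longmapsto\theta_{1*}(g_{\lambda_1})\cdots\theta_{m*}(g_{\lambda_m}).
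\]
A sequence of words thus gives a \emph{word map} $H^\Lambda\to H^{\bN}$, where $\bN=\{1,2,\ldots\}$. Composition of word maps corresponds to substitution of words.

\begin{lem}\label{lem:words}
The effect of a word map on homology depends only on the words.
\end{lem}
\begin{proof}
Let $(\theta_i)$ and $(\theta'_i)$ be two choices for one word, and let $D$ be a block. The regions between consecutive $\theta_i(D)$ are blocks by \eqref{eq:block}, as are those between the outermost ones and distant standard curves. The same holds for the $\theta'_i(D)$. So some homeomorphism $u$ supported in a block satisfies $u\theta_i=\theta'_i$ on $D$ for all $i$.

On a finitely generated subgroup of $H^\Lambda$, the finitely many coordinates occurring in a given word are supported in a single block $D$. Choosing $u$ for each word, we see that the two word maps are conjugate on every finitely generated subgroup.
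\end{proof}

\begin{prop}\label{prop:P}
The word map $P\colon H^\bN\to H^\bN$ with words $(g_1g_2\cdots g_n)_{n}$ is a homology isomorphism.
\end{prop}
\begin{proof}
It suffices to use coefficients in an arbitrary field. Then $C=H_*(H^\bN)$ is a connected graded cocommutative coalgebra. Let $\mu\colon C\otimes C\to C$ be induced by the words $(g_ng'_n)_n$. Let $\sigma\colon C\to C$ be induced by the words $(g_{n-1})_n$, the first word being empty. For coalgebra endomorphisms put $\phi*\psi=\mu(\phi\otimes\psi)\Delta$. By Lemma \ref{lem:words}, $\mu$ is unital and
\[
P=(\sigma P)*\id,\qquad\sigma P=P\sigma.
\]
The coalgebra endomorphism $(\id\otimes\mu)(\Delta\otimes\id)$ of $C\otimes C$ is bijective, being unitriangular with respect to the degree of the first factor. Since $C\otimes C$ is the categorical product of cocommutative coalgebras, each equation $\phi*\psi=\chi$ has a unique solution $\psi$. Define $Q$ by $\sigma*Q=\id$. Then $(\sigma P)*(QP)=P=(\sigma P)*\id$, so $QP=\id$.

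It remains to show that $Q$ is injective. A non-zero $v\in\ker Q$ of least degree is primitive, since $Q\otimes Q$ is injective on tensors of lower-degree elements. Hence $v=\sigma v+Qv=\sigma v$. But then $Pv=\sigma Pv+v=P\sigma v+v=Pv+v$, a contradiction.
\end{proof}

\subsection{Fragmentation}

For $n\geq1$ let $N_n^0$ be the block between $\gamma_{2n}$ and $\gamma_{2n+1}$. Inductively, cut $N_n^j$ into three blocks and let $N_n^{j+1}$ be the middle one. Let $G_{(n)}\subset G$ consist of the classes that are the identity on $N_n^j$ for some $j$. Let $\cI$ be the poset of infinite subsets of $\bN$ of density zero, under reverse inclusion, and put $G_I=\bigcap_{n\in I}G_{(n)}$.

\begin{lem}\label{lem:frag}
The map $\hocolim_{I\in\cI}BG_I\to BG$ is a weak equivalence.
\end{lem}
\begin{proof}
Its homotopy fibre is the nerve of the poset of pairs $(I,gG_I)$. Identify such a pair with the set $\{(n,gG_{(n)})\mid n\in I\}$. The order becomes reverse inclusion, and an infinite subset of an element is again an element.

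Take finitely many elements $(I_i,g_iG_{I_i})$, indexed by $i\in\bZ/r$. Since the $g_i$ fix $x$, we may choose $n_k\in I_k$, for $k\in\bN$, growing so quickly that $\{n_k\}\in\cI$ and that the blocks $g_k(N^0_{n_k})$ lie in order to the right of $\gamma_1$, separated by terms of the chain. By \eqref{eq:block} the regions between them are blocks, so some $g\in G$ agrees with $g_k$ on $N^0_{n_k}$ for every $k$. The element $z=\{(n_k,gG_{(n_k)})\}$ has infinite intersection with each given element $s$. The inclusions $s\supset s\cap z\subset z$ contract the given finite subposet.
\end{proof}

\begin{prop}\label{prop:G}
The group $G$ is acyclic.
\end{prop}
\begin{proof}
For $1\leq m<n$, let $W(m,n)$ be the union over $j$ of the regions between $N_m^j$ and $N_n^j$. Define $W(0,n)$ likewise, with $\gamma_{-j}$ in place of $N_m^j$. Each step of these unions adds a block on either side, so $W(m,n)$ is the image of an admissible embedding. Let $H(m,n)\cong H$ be the corresponding subgroup of $H$. For $I=\{i_1<i_2<\cdots\}$ and $i_0=0$ we have $G_I=\prod_kH(i_{k-1},i_k)$.

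Keeping only the part of a class to the left of $N_n^j$ defines a homomorphism $G_{(n)}\to H(0,n)$. Together these give
\[
G_I\longrightarrow F_I:=\prod_{n\in I}H(0,n),
\]
naturally in $I$, where the maps between the $F_I$ are the projections. After identifying both sides with $H^\bN$, this is the word map of Proposition \ref{prop:P}. By Lemma \ref{lem:frag}, $G$ therefore has the homology of $\hocolim_\cI BF_I$.

This space is weakly contractible. Given a finite subposet $\cI_0$, choose $J\in\cI$ disjoint from all its members. The inclusions $F_I\to F_I\times F_J=F_{I\cup J}$ define a map $\hocolim_{\cI_0}BF_I\to\hocolim_\cI BF_I$. The relations $I\cup J\supset I$ give a homotopy from it to the inclusion, and the relations $I\cup J\supset J$ give a homotopy from it to a constant map.
\end{proof}

\subsection{Homological stability}

A \emph{tethered piece} in $U$ is a parametrised piece of type $e$ that does not have $x$ as an end, together with an arc outside it joining its boundary basepoint to a basepoint of $\partial U$. Let $X$ be the complex whose simplices are isotopy classes of systems of tethered pieces that are disjoint away from the basepoint of $\partial U$. The order of the arcs there makes $X$ a semi-simplicial set, as in \cite[\S3]{PW1}.

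\begin{lem}
The complex $X$ is contractible.
\end{lem}
\begin{proof}
A finite set $L$ of vertices misses a neighbourhood of $x$. Choose $N$ disjoint parametrised pieces of type $e$ in that neighbourhood, away from $x$. Collapse them to points and consider the arc complex of Theorem \ref{thm:arcs}(1). Choosing a tether for each isotopy class of arcs embeds this complex as a full subcomplex $Y\subset X$. Let $X'$ be the full subcomplex spanned by $L$ and $Y$.

If $\tau$ is a simplex with vertices in $L$, then $\operatorname{Lk}(\tau)\cap Y$ is the arc complex of the same kind in the connected surface obtained by cutting out $\tau$. Here $\Delta$ consists of the copies of the basepoint. Thus $Y$ and all of these links are $(N-2)$-connected. By the bad simplices argument \cite[Corollary 2.2]{HV17}, so is $X'$. As $L$ and $N$ are arbitrary, $X$ is contractible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ray}]
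Cut a $p$-simplex out of $U$. For large $n$, the part to the left of $\gamma_n$ has a type $a$ with $a+e=a$ and $a+(p+1)e=e$, so $a=e$. Hence the complement is again homeomorphic to $(U,x)$. It follows that $\Map(U,x)$ acts transitively on $p$-simplices, with stabilisers isomorphic to $\Map(U,x)$.

Suppose inductively that $H_q(\Map(U,x))=0$ for $0<q<d$. One vertex of an edge is carried to the other by a half twist supported near the edge, which commutes with the stabiliser of the edge. The two face maps in Lemma \ref{lem:ss} therefore agree, and the inclusion of a vertex stabiliser is an isomorphism on $H_d$. This inclusion is isomorphic to the map given by adding one term to the left of $U$. The colimit of these maps is $G$, so $H_d(\Map(U,x))\cong H_d(G)=0$.
\end{proof}

\section{Cutting along arcs}\label{s:arcs}

In this section we prove Theorem \ref{thm:B}. We fix $\Sigma$ and put $\beta=[\GrB(\Sigma)]$.

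\subsection{Stabilised groups}\label{ss:stab}

A \emph{marked surface} is a compact surface $A$ with a non-empty finite set of disjoint intervals in $\partial A$. Let $A_n$ be obtained by attaching a row of $n$ copies of $\fB(\Sigma)$ along each interval by boundary connected sum, and set
\[
\Gamma(A)=\operatorname{colim}_n\Map(A_n).
\]
We have $[A_n]=[A]+\beta$ for $n\geq1$. Arcs in $A_n$ will always end in $\partial A$, outside the marked intervals.

Now let $A$ be any compact surface and $S=A\mathbin{\#}\GrB(\Sigma)$. Let $O$ be the set of ends of $S$ that are the level end of a piece $\fL(\beta)$. It is infinite and invariant. Let $y=(y_1,\ldots,y_m)$ be distinct points of $O$, with disjoint neighbourhoods of this form. After we drop the first term of each, their complement has a type $c$ with $c+\beta=c$ and $c+m\beta=[A]+\beta$. So $c=[A]+\beta$. Absorbing this last $\beta$ into one neighbourhood gives
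\begin{equation}\label{eq:decomp}
S=A'\cup U_1\cup\cdots\cup U_m,\qquad U_i\cong\fL(\beta)\text{ with level end }y_i,
\end{equation}
where $A'$ is $A$ minus $m$ open discs. We record two consequences.
\begin{enumerate}
\item[(a)] Germs of homeomorphisms carrying $y_1,\ldots,y_m$ to distinct points of $O$ extend simultaneously to a homeomorphism of $S$.
\item[(b)] The classes that are the identity near $y$ form a copy of $\Gamma(A')$, where each new boundary circle of $A'$ carries one marked interval.
\end{enumerate}

\subsection{The non-planar case}

Suppose that $\Sigma$ has positive genus, so that $[A]+\beta=\beta$ for all compact $A$.

\begin{prop}\label{prop:nonplanar}
The group $\Gamma(A)$ is acyclic for every marked surface $A$.
\end{prop}
\begin{proof}
We prove that $H_d(\Gamma(A))=0$ by induction on $d\geq1$, and then on the number of boundary circles. If there is one circle, then $A_n\cong\fB(\Sigma)$ and the main theorem of \cite{PW1} applies.

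Otherwise, choose $b_0$ and $b_1$ on different circles. The complex of Theorem \ref{thm:arcs}(2) for $A_n$ is contractible, and is semi-simplicial via the order at $b_0$. The group $\Gamma(A)$ acts on the colimit over $n$. Cutting $A_n$ along a $p$-simplex leaves a connected surface of infinite genus with the same ends. Its boundary pattern depends only on $p$, by the ordering condition. So the action is transitive on $p$-simplices, and each stabiliser is $\Gamma(A'')$ for a marked surface $A''$. For a vertex, $A''$ has one boundary circle fewer than $A$. Lemma \ref{lem:ss} completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(2)]
First let $A$ be compact. Fix $y\in O$ and let $\Gamma\subset\Map(S)$ consist of the classes that are the identity near $y$. Consider the semi-simplicial set of tuples $(g_0\Gamma,\ldots,g_p\Gamma)$ for which the ends $g_i(y)$ are distinct. It is contractible, since any finite subcomplex is coned off by a vertex lying over a new point of $O$. By (a), $\Map(S)$ is transitive on $p$-simplices. By (b) and Proposition \ref{prop:nonplanar}, the stabilisers are acyclic. So $\Map(S)$ is acyclic by Lemma \ref{lem:ss}.

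In general, the homotopy fibre of $B\Map(S)\to B(SO(2)\wr\mathfrak S_n)$ is $B\Map(S')$, where $S'$ is obtained by replacing the $n$ punctures of $S$ with boundary circles. This is acyclic by the compact case.
\end{proof}

\subsection{The planar case}

Suppose now that $\Sigma$ has genus zero. For a marked surface $A$ we can write $A_n=\bar A_n\sm K_n$, with $\bar A_n\cong A$ and $K_n$ compact and totally disconnected. Filling in $K_n$ gives a surjection $\Gamma(A)\to\Map(A)$, whose kernel we denote by $\Lambda(A)$.

\begin{prop}\label{prop:planar}
The group $\Lambda(A)$ is acyclic for every marked surface $A$.
\end{prop}
\begin{proof}
We use induction on the rank of $H_1(A)$. The disc is covered by \cite{PW1}. Otherwise, choose a non-separating arc in $A$, let $A''$ be the result of cutting along it, and thicken it to a band of parallel arcs $\alpha_t$, $t\in(0,1)$. For a finite set $T\subset(0,1)$ write $\alpha_T=(\alpha_t)_{t\in T}$. For $P\subset\operatorname{int}\bar A_n$, let $X_T(P)$ be the set of isotopy classes, relative to endpoints, of arc systems in $\bar A_n\sm P$ that become isotopic to $\alpha_T$ in $\bar A_n$. These form a semi-simplicial set $X(P)$ with $p$-simplices $\bigsqcup_{|T|=p+1}X_T(P)$. The group $\Lambda(A)$ acts on $X=\operatorname{colim}_nX(K_n)$.

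\emph{Contractibility.} First let $P$ be finite. Let $\cD$ be the identity component of the diffeomorphism group of $\bar A_n$ relative to the boundary, and put $\cD_T=\{h\in\cD\mid h(\alpha_T)\cap P=\varnothing\}$. The open sets $\cD_{\{t\}}$ cover $\cD$, and the $\cD_T$ are their finite intersections. For a compact surface with boundary, the relative diffeomorphism group and the spaces of arc systems with fixed endpoints have contractible components \cite{Gra73}. The map $h\mapsto h|_{\alpha_T}$ fibres $\cD_T$ over the components indexed by $X_T(P)$ of the space of arc systems in $\bar A_n\sm P$. Its fibre is connected, since the mapping class group of the cut surface injects into that of $\bar A_n$, and hence it is contractible. So $\cD_T\to X_T(P)$ is a weak equivalence. By \cite[Proposition 4.1]{Seg68} we get $|X(P)|\simeq\cD\simeq *$.

The same then holds when $P$ is a finite disjoint union of closed discs. Such sets form a neighbourhood basis of $K_n$, and $X(K_n)$ is the filtered colimit of the corresponding $X(P)$. Thus $X$ is contractible.

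\emph{Orbits and stabilisers.} A $p$-simplex cuts $A_n$ into $p$ strips, of types $a_1,\ldots,a_p\leq\beta$, and one further component. By \eqref{eq:absorb} the latter has type $[A'']+\beta$ for large $n$. Homeomorphic compact totally disconnected subsets of the interior of a connected surface are ambient isotopic: both can be moved into one disc, where the classification and the Alexander trick apply. Together with \eqref{eq:absorb}, this shows that all tuples $(a_i)$ occur.

It also shows that two simplices with the same $T$ and the same $(a_i)$ lie in one $\Lambda(A)$-orbit. Indeed, carry one to the other by an isotopy of $\bar A_n$, and then move the image of $K_n$ back to $K_n$ within each complementary component. Finally, as $\Map(A'')\to\Map(A)$ is injective, the stabiliser is $\Lambda(A'')\times\prod_iM(a_i)$, where $M(a)$ is the mapping class group of the one-holed surface of type $a$.

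\emph{The spectral sequence.} Take coefficients in a field $k$ and put $R=\bigoplus_{a\leq\beta}H_*(M(a))$. Juxtaposition of strips makes $R$ an algebra, with augmentation $\epsilon\colon R\to k$ induced by the maps $M(a)\to1$. Since $\Lambda(A'')$ is acyclic by induction, the spectral sequence of the action has
\[
E^1_{p,*}=\bigoplus_{|T|=p+1}R^{\otimes p}.
\]
The inner faces multiply adjacent factors and the two outer faces apply $\epsilon$. Let $u$ be the generator of $H_0(M(\beta))$. By \eqref{eq:absorb} and the acyclicity of $M(\beta)$ \cite{PW1}, we have $ru=\epsilon(r)u$ for all $r\in R$. Hence, on the subcomplex where all labels are less than a given $t$, the map
\[
(T;r_1\otimes\cdots\otimes r_p)\longmapsto(-1)^{p+1}(T\cup\{t\};r_1\otimes\cdots\otimes r_p\otimes u)
\]
is a chain homotopy from the inclusion to the augmentation onto the vertex $\{t\}$. Every chain lies in such a subcomplex. So $E^2$ is $k$, concentrated in bidegree $(0,0)$.
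\end{proof}

\begin{lem}\label{lem:N}
Let $A$ be compact and let $y$ consist of $m\geq3$ distinct points of $O$. Then the forgetful map $\Map(S,y)\to\Map(A,y)$ is surjective, and its kernel $N$ is acyclic.
\end{lem}
\begin{proof}
Use the decomposition \eqref{eq:decomp}. The map $\Map(A')\to\Map(A,y)$ is surjective, which gives the first claim. Its kernel is the group $\bZ^m$ of twists about the curves $\partial U_i$. Let $\Gamma_i\subset\Map(U_i,y_i)$ and $N_0\subset N$ be the normal subgroups of classes that are the identity near $y_i$ and near $y$ respectively. By (b) and Proposition \ref{prop:planar}, applied to the annulus and to $A'$, both $\prod_i\Gamma_i$ and $N_0$ map onto $\bZ^m$ with acyclic kernel. So $\prod_i\Gamma_i\to N_0$ is a homology isomorphism.

The Alexander trick gives an inclusion $\prod_i\Map(U_i,y_i)\to N$. The induced map
\[
\textstyle\prod_i\Map(U_i,y_i)/\Gamma_i\longrightarrow N/N_0
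\]
is injective by \S\ref{ss:mcg}. It is also surjective. Indeed, let $g$ fix $y_i$ and let $V$ be a small piece around $y_i$. The complements of $V$ and $g(V)$ in $U_i$ both have type $\beta$ by \eqref{eq:absorb}, so $g|_V$ extends over $U_i$. Comparing Lyndon--Hochschild--Serre spectral sequences, we see that $N$ has the homology of $\prod_i\Map(U_i,y_i)$. This group is acyclic by Theorem \ref{thm:ray}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(1)]
Write $S=A\sm K$. Let $\cH$ be the singular simplicial group of $\Homeo(A)$, and $\cG\subset\cH$ that of the stabiliser of $K$. By our convention on punctures this stabiliser is $\Homeo(S)$. The homotopy fibre of the forgetful map is therefore $\cH/\cG$.

First let $A$ be compact. Let $C_p$ be the singular set of the ordered configuration space of $3(p+1)$ points in $\operatorname{int}A$, and $X_p$ the discrete set of such configurations contained in $O$. Both are semi-simplicial, with face maps forgetting a triple of points. Any finitely many triples are disjoint from a further one. Hence $|X_\bullet|$ is contractible, and so is $|C_\bullet|$ by the corresponding criterion for topological flag complexes \cite[Theorem 6.2]{GRW14}. Evaluation gives maps
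\[
\cH/\cG\xleftarrow{\ \simeq\ }|\cH\times_\cG X_\bullet|\longrightarrow|C_\bullet|\simeq *.
\]
By (a), the right-hand map in degree $p$ is the fibration $\cH/\cG_y\to\cH/\cH_y$, where subscripts denote stabilisers of some $y\in X_p$. As $y$ has at least three points, $\cG_y$ and $\cH_y$ have contractible components. So the fibre is $BN$, which is acyclic by Lemma \ref{lem:N}. Thus $\cH/\cG$ is acyclic.

For non-compact $A$, note that a simplex of $\cH/\cG$ is determined by the family of subsets $h_t(K)$, $t\in\Delta^p$. By parametrised isotopy extension \cite{Sie72}, applied to a disc containing $K$, this family is realised by homeomorphisms supported in a compact subsurface. So $\cH/\cG$ is the increasing union of its analogues for compact subsurfaces, and is again acyclic.
\end{proof}

\section{Proof of uncountability}\label{s:unc}

In this section we map subgroups of $\Map(S)$ to $\bV=\bR^\bN/\ell^\infty$, the real sequences modulo the bounded ones. Recall that $H_i(\bV;\bQ)=\Lambda^i_\bQ\bV$. Since $|\Map(S)|\leq2^{\aleph_0}$, only lower bounds need proof in Theorem \ref{thm:D}.

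\subsection{Quasimorphisms}

Let $\Gamma$ be a group of mapping classes fixing two ends $*$ and $x$. A \emph{collar} is a four-holed sphere bounded by two cross-curves and by two curves that cut off pieces of non-zero type. It \emph{spans} the region between its cross-curves. Every region whose type is a sum of two non-zero types is spanned by a collar, and disjoint collars span disjoint regions. A collar $Z$ is \emph{displaceable} if $gZ\cap Z=\varnothing$ for some $g$ representing an element of $\Gamma$. Inverting $g$ if necessary, we may then assume that $gZ$ lies to the right of $Z$.

\begin{lem}\label{lem:qm}
Let $\cY$ be a $\Gamma$-invariant set of isotopy classes of collars, no two of which have disjoint representatives. Let $Z\in\cY$ and suppose that $\Gamma$ contains the classes supported in $Z$. Then there are $f\in[\Map(Z),\Map(Z)]$ and a homogeneous quasimorphism $\varphi\colon\Gamma\to\bR$ of defect at most $1$ with $\varphi(f)\geq1$, such that $\varphi$ vanishes on every class that is the identity on a member of $\cY$ or preserves a member of $\cY\sm\Gamma Z$.
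\end{lem}
\begin{proof}
We use two results of Bestvina, Bromberg and Fujiwara. First, $\Gamma$ acts on a hyperbolic graph containing the curve graphs $\cC(Y)$, $Y\in\cY$, equivariantly as disjoint convex subgraphs, whose projections to one another have uniformly bounded diameter \cite[\S4]{BBF15}. The required axioms are checked in infinite type in \cite[\S2.3]{HQR22}; the family there is one orbit, but the proof uses only that its members overlap.

Second, let $f$ be loxodromic with quasi-axis $\ell$. Suppose that the projections of $g\ell$ to $\ell$ are uniformly bounded over all $g$ that do not fix both endpoints of $\ell$. Then for every $\eta$ there is a homogeneous quasimorphism that is positive on $f$ and vanishes on elliptic elements, and also on loxodromic elements all of whose conjugates have quasi-axes with projection to $\ell$ of diameter at most $\eta$. This is \cite[Corollary 3.2]{BBF16}, applied to a high power of $f$.

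The stabiliser of $Z$ acts on the Farey graph $\cC(Z)$ through $PSL_2(\bZ)$, in which the image of $\Map(Z)$ has finite index. A non-zero homogeneous quasimorphism of $PSL_2(\bZ)$ does not restrict to a homomorphism on any finite-index subgroup. It is therefore non-zero on some $f\in[\Map(Z),\Map(Z)]$. This $f$ is pseudo-Anosov, since the commutator subgroup of the level two subgroup contains no non-trivial elliptic or parabolic element. It is not conjugate in $PSL_2(\bZ)$ to its inverse, so no element swaps the endpoints of its axis. The hypothesis on $g\ell$ now holds for $gZ=Z$ by weak proper discontinuity \cite{BF02}, and for $gZ\neq Z$ by the first result.

A class that is the identity on a member of $\cY$ is elliptic. A class preserving a member of $\cY\sm\Gamma Z$ is either elliptic, or each of its conjugates has a quasi-axis in some $\cC(Y)$ with $Y\neq Z$. So the second result gives $\varphi$, after rescaling it and replacing $f$ by a power.
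\end{proof}

\begin{lem}\label{lem:Phi}
Let $U$ be a piece around an end $x$ of $S$, and let $G'\subset\Map(S,x)$ be a subgroup. Suppose given surfaces $S_n\supset U$, groups $\Gamma_n\subset\Map(S_n)$, compact subsurfaces $Z_n\subset U$ converging to $x$, and homogeneous quasimorphisms $\varphi_n$ on $\Gamma_n$ of defect at most $1$ that vanish on classes that are the identity on $Z_n$. Suppose that each representative $g$ of an element of $G'$ agrees, for all large $n$, with a representative $g_n$ of an element of $\Gamma_n$ on a neighbourhood of $x$ independent of $n$. Then $\Phi(g)=(\varphi_n(g_n))_n$ defines a homomorphism $G'\to\bV$ that kills the classes that are the identity near $x$.
\end{lem}
\begin{proof}
For large $n$, two choices of $g_n$ differ by a map that is the identity on $Z_n$, and so do $(gg')_n$ and $g_ng'_n$. The bound on the defects makes $\Phi$ a well-defined homomorphism on homeomorphisms. If $g$ is the identity near $x$, or is isotopic to the identity, then for large $n$ the restriction $g_n|_{Z_n}$ is isotopic within $U$ to the inclusion. Hence $\varphi_n(g_n)=0$.
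\end{proof}

\subsection{Ends that are not attracting}

\begin{proof}[Proof of Theorem \ref{thm:D}(1)]
Let $x$ be the given end. It is not a puncture, since punctures are attracting. All neighbourhoods of $x$ below are chosen to miss the rest of its orbit. We first construct $S_n$ and $\Gamma_n$ as in Lemma \ref{lem:Phi} for $G'=\Map(S,x)$, together with disjoint collars $Z_n\to x$ such that $Z_n$ is not displaceable by $\Gamma_n$.

Delete an interior point $*$ from $S$ to get $S'$. If every neighbourhood of $x$ contains a collar that is not displaceable by $\Map(S',*,x)$, take $S_n=S'$ and $\Gamma_n=\Map(S',*,x)$.

Otherwise, fix a piece $U$ around $x$ in which all collars are displaceable. Choose a neighbourhood basis of pieces $U=U_0\supset U_1\supset\cdots$ whose successive differences are spanned by collars. Let $d_n$ be the type of $U\sm\operatorname{int}U_n$ and $c$ the type of $S\sm\operatorname{int}U$. Displacing to the right a collar that spans $U\sm\operatorname{int}U_n$ shows two things:
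\begin{itemize}
\item $U_n$ contains a region of type $d_n$;
\item $c=c+a_n$, where $d_n\leq a_n\leq d_m$ for some $m$. Here $a_n$ is the type of the region between $\partial U$ and its image.
\end{itemize}
Suppose that, for some $n$, every $d_m$ is at most a multiple of $d_n$. By the first point, $U$ is a chain of regions whose types lie between $a_n$ and multiples of $a_n$. Then $U\cong\fL(a_n)$ by Lemma \ref{lem:swindle}. By the second point, the shift of this chain extends to a homeomorphism of $S$, and $x$ is attracting. This is a contradiction.

So for each $n$ there is $m>n$ such that $d_m\not\leq kd_n$ for all $k$. Let $Z_n$ span $U_n\sm\operatorname{int}U_m$. Let $S_n$ be obtained by gluing $\fL(d_n)$ to $U$, let $*$ now denote the level end of $\fL(d_n)$, and put $\Gamma_n=\Map(S_n,*,x)$. If $gZ_n$ lay to the right of $Z_n$, then $g^{-1}$ would carry $U\sm\operatorname{int}U_m$ to a region on the left of $Z_n$, giving $d_m\leq kd_n$ for some $k$. So $Z_n$ is not displaceable. Given a homeomorphism $g$ of $S$ fixing $x$, choose a piece $V$ around $x$ with $V,gV\subset\operatorname{int}U$. For large $n$, their complements in $U$ have types at most $d_n$. Their complements in $S_n$ are then both $\fL(d_n)$ by Lemma \ref{lem:swindle}, so $g|_V$ extends to an element of $\Gamma_n$. Passing to a subsequence makes the $Z_n$ disjoint.

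In either case Lemma \ref{lem:qm}, with $\cY=\Gamma_nZ_n$, gives $f_n$ and $\varphi_n$, and Lemma \ref{lem:Phi} gives $\Phi$. Homogeneous quasimorphisms are additive on commuting elements, so
\[
\textstyle\Phi\bigl(\prod_nf_n^{k_n}\bigr)=(k_n\varphi_n(f_n))_n.
\]
The transfer of $\Phi$ is a homomorphism $\Map(S)\to\bV$. It satisfies the same formula, since these products are the identity near the other points of the orbit of $x$. Take $k_n=n$ on a set $I\subset\bN$ and $k_n=0$ elsewhere, where $I$ runs through $2^{\aleph_0}$ infinite sets with pairwise finite intersections. We obtain a free abelian subgroup of rank $2^{\aleph_0}$ that injects into $\bV$. Its rational homology injects into that of $\bV$, hence into that of $\Map(S)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:E}]
By Theorem \ref{thm:C} it suffices to show that (2) implies (3). Let $S$ be self-similar at $x$. If $x$ is moved by a homeomorphism, (3) follows from Lemma \ref{lem:moved}. Otherwise $x$ is attracting by Theorem \ref{thm:D}(1). So the complements of a neighbourhood basis of $x$ all have the same type $d$.

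In a copy of $S$ inside $S$, the copy of $x$ must be $x$ itself, for otherwise small neighbourhoods of the two could be swapped. Hence every neighbourhood of $x$ contains a region of type $d$, and $2d\leq d$. Write $d=2d+c$ and put $e=d+c$. Then $2e=e$ and $d\leq e\leq d$. Thus $S=\fL(a_1,a_2,\ldots)$ with $e\leq a_n\leq e$, and $S\cong\fL(e)$ by Lemma \ref{lem:swindle}.
\end{proof}

\subsection{Countably many ends}

\begin{proof}[Proof of Theorem \ref{thm:D}(2)]
Let $x$ be an end of maximal Cantor--Bendixson rank, chosen to be non-planar if there are finitely many ends. It has finite orbit and is not a puncture. By part (1) we may assume that it is attracting, so that some homeomorphism $h$ restricts to the shift of a neighbourhood $U=\fL(a)$, $a\neq0$. After shrinking $U$ and passing to a power, $U$ misses the rest of the orbit of $x$, the map $h$ fixes that orbit pointwise, and the first term of $U$ is spanned by a collar $Z$.

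\emph{Flux.} Extend $U$ to the bi-infinite chain $W$, with left end $*$, and again write $h$ for its shift. Put $\Gamma=\Map(W,*,x)$. By Lemma \ref{lem:swindle}, every germ of a homeomorphism fixing $x$ extends to an element of $\Gamma$. If $a$ is compact, let the \emph{size} of a region be its genus. Otherwise let it be its number of ends of the maximal rank occurring in $a$. Size is finite and additive, so it defines a position for each cross-curve, up to a common constant. Each element of $\Gamma$ translates all positions by the same amount. Normalising, we get a surjection $\nu\colon\Gamma\to\bZ$, with kernel $\Gamma_0$ say, and $N=\nu(h)>0$. It depends only on germs at $x$, so it is also defined on $\Map(S,x)$. Let $G'$ be its kernel there.

\emph{The homomorphism.} No $\Gamma$-translate of $Z$ is displaceable by $\Gamma_0$, since its two cross-curves have different positions. Choose a maximal $\Gamma_0$-invariant set $\cY\subset\Gamma Z$ that contains $Z$ and has no two disjoint members. Apply Lemma \ref{lem:qm} to $\Gamma_0$ and $\cY$. If $\nu(s)\neq0$, then $sZ$ either lies in $\cY\sm\Gamma_0Z$ or, by maximality, is disjoint from a member of $\cY$. Thus
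\begin{equation}\label{eq:delta}
\varphi(sfs^{-1})=\varphi(f)\ \text{ if }\nu(s)=0,\qquad\varphi(sfs^{-1})=0\ \text{ otherwise.}
\end{equation}
Put $\varphi_n(g)=\varphi(s_n^{-1}gs_n)$, where $\nu(s_n)=n$. This does not depend on the choice of $s_n$, and choosing $s_{n+N}=hs_n$ makes $s_nZ$ converge to $x$. Lemma \ref{lem:Phi} gives $\Phi\colon G'\to\bV$. It satisfies $\Phi(ugu^{-1})=T^{\nu(u)}\Phi(g)$, where $T$ is the shift of $\bV$. As the image of $\nu$ is infinite cyclic, $\Phi$ extends to a homomorphism $\Psi\colon\Map(S,x)\to\bV\rtimes_T\bZ$ lifting $\nu$.

\emph{The cycles.} Let $k=i-1\geq1$. For $0\leq j<k$ put $E_j=\prod_{q\geq0}\Map(h^{qk+j}Z)$, and let $E=\prod_jE_j$. There is a natural homomorphism $E\to G'$, under which the shift endomorphism $\theta$ of $E$ corresponds to conjugation by $h^k$. Hence the mapping torus $M$ of $B\theta$ maps to $B\Map(S,x)$.

For $0<\alpha<1$ let $F_{j,\alpha}\in E_j$ have $q$th coordinate $f^{\lfloor q^\alpha\rfloor}$. Every coordinate of $F_{j,\alpha}\theta(F_{j,\alpha})^{-1}$ is $1$ or $f$, so this element is a product of commutators in $E_j$. Therefore, for distinct $\alpha_0,\ldots,\alpha_{k-1}$, the cross product
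\[
w=[F_{0,\alpha_0}]\times\cdots\times[F_{k-1,\alpha_{k-1}}]\in H_k(E;\bQ)
\]
is $\theta$-invariant. By the Wang sequence it is the boundary of a class $z\in H_i(M;\bQ)$.

\emph{Detection.} Consider the image of $z$ under
\[
H_i(M)\to H_i(\Map(S))\xrightarrow{\text{transfer}}H_i(\Map(S,x))\xrightarrow{\Psi_*}H_i(\bV\rtimes\bZ)\xrightarrow{\partial}\Lambda^k_\bQ\bV,
\]
with rational coefficients, where $\partial$ is the Wang boundary map. Since $\pi_1M$ fixes the orbit of $x$ pointwise, the transfer is a sum of conjugates of $z$, one for each point of the orbit. For a point other than $x$, the corresponding conjugate of $E$ is the identity near $x$. The resulting map $\pi_1M\to\bV\rtimes\bZ$ then factors through $\bZ$, so it kills $z$ because $i\geq2$.

For the remaining term, let $v_{\alpha,s}\in\bV$ be the sequence with value $\varphi(f)q^\alpha$ at $qkN+s$, for each $q$, and $0$ elsewhere. It depends only on $\alpha$ and on $s\in\bZ/kN$. These elements are linearly independent and $Tv_{\alpha,s}=v_{\alpha,s+1}$. By \eqref{eq:delta} we have $\Phi(F_{j,\alpha})=v_{\alpha,jN}$. The map $M\to B(\bV\rtimes\bZ)$ covers a map of circles of degree $kN$, so the image of $z$ is, up to sign,
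\[
\sum_{r=0}^{kN-1}T^r\Phi_*(w)=\sum_{r\in\bZ/kN}v_{\alpha_0,r}\wedge v_{\alpha_1,N+r}\wedge\cdots\wedge v_{\alpha_{k-1},(k-1)N+r}.
\]
These sums are linearly independent as $\{\alpha_j\}$ runs through $2^{\aleph_0}$ disjoint $k$-element subsets of $(0,1)$.
\end{proof}

We finish by showing that degree one must be excluded. \emph{Jacob's ladder} is the bi-infinite chain of two-holed tori.

\begin{prop}\label{prop:ladder}
If $W$ is Jacob's ladder, then $H_1(\Map(W))\cong(\bZ/2)^2$.
\end{prop}
\begin{proof}
Keep the notation $\Gamma$, $\Gamma_0$ from above, let $h$ be the shift by one handle, and write $[p,q]$ for the region between the $p$th and $q$th standard curves. The quotient $\Map(W)/\Gamma_0$ is infinite dihedral, so it suffices to show that $\Gamma_0$ vanishes in $H_1(\Gamma)$.

Let $g\in\Gamma_0$. Choose a bi-infinite sequence of standard curves $\gamma$ so sparse that the sets $\gamma\cup g\gamma$ lie inside disjoint regions $[p,q]$. As $\gamma$ and $g\gamma$ have the same position, a homeomorphism supported in $[p,q]$ agrees with $g$ on $\gamma$. Thus $g$ is a product of two classes, each fixing a bi-infinite sequence of standard curves. Splitting these into two halves and using symmetry, we reduce to $f=\prod_{n\geq1}f_n$ with $f_n$ supported in $[p_{n-1},p_n]$. By merging terms, we may assume that $l_n=p_n-p_{n-1}$ is non-decreasing.

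Define $C_1=f_1$, $C'_n=h^{l_n}C_nh^{-l_n}$ and $C_{n+1}=C'_nf_{n+1}$. Then $C_n$ is supported in $[p_{n-1},p_n]$ and $\prod_nC_n=(\prod_nC'_n)f$. Putting $D_n=\prod_{j=0}^{l_n-1}h^jC_nh^{-j}$, we have
\[
C_n\cdot hD_nh^{-1}=D_n\cdot C'_n,
\]
with all four factors supported in $[p_{n-1},p_{n+1}]$. Multiply these identities over all even $n$, and separately over all odd $n$. This shows that $\prod_nC_n$ and $\prod_nC'_n$ agree in $H_1(\Gamma)$, so $f$ vanishes there.
\end{proof}

\end{document}
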